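# Prime number theorems for Kochergin flows, Arnol'd flows and an analytic mixing diffeomorphism

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kanigowski proved a prime number theorem along a subsequence of times for Kochergin flows with certain Liouville rotation numbers. We remove the subsequence in two settings. The first covers every power singularity and an explicit dense class of rotation numbers. The second covers almost every rotation number, for weak power singularities and for logarithmic ones (Arnol'd flows). Both results are uniform in the starting point. We also answer Kanigowski's question whether a mixing system can satisfy a prime number theorem, with a real-analytic example.

## 1. Results

Let $x\mapsto x+\alpha$ be a minimal translation of $\mathbb T^d$, and let $f:\mathbb T^d\to(0,\infty]$ be continuous. We consider two kinds of roof $f$.

* A *smooth* roof is finite and $C^\infty$.
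* A roof of *exponent* $\beta\in[0,1)$ has $d=1$, is finite and $C^\infty$ off $0$, and satisfies, for some $A_\pm>0$ and every $i\ge0$,
$$f^{(i)}(x)\sim A_\pm \frac{d^i}{dx^i}|x|^{-\beta}\qquad(x\to0^\pm).\tag{1}$$
When $\beta=0$, replace $|x|^{-\beta}$ by $\log(1/|x|)$.

Let $X$ be the quotient of $\mathbb T^d\times\mathbb R$ by the relations $(x,s+f(x))\sim(x+\alpha,s)$ for $f(x)<\infty$, and let $\pi$ be the projection. The special flow $T_t\pi(x,s)=\pi(x,s+t)$ preserves normalised Lebesgue measure $\mu$.

For $\beta>0$ this is a Kochergin flow, with $\gamma=-\beta$ in the notation of [K]. The space $X$ is the torus minus the fixed point, and the flow is mixing for every irrational $\alpha$ [Ko]. For $\beta=0$ and $A_+\ne A_-$ it is an Arnol'd flow, which is mixing for almost every $\alpha$ [KS].

We say that **(PNT)** holds if, for every $\psi\in C_0(X)+\mathbb C$ and both signs,
$$\sup_{\mathbf x\in X}\Big|\sum_{p\le N}\psi(T_{\pm p}\mathbf x)\log p-\int_0^N\psi(T_{\pm t}\mathbf x)\,dt\Big|=o(N)\qquad(N\to\infty).\tag{2}$$
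For Kochergin flows these $\psi$ are all the continuous functions on the torus. The integral cannot then be replaced by $N\int\psi\,d\mu$, because orbits may linger near the fixed point.

**Previous results.** Kanigowski [K, Theorem 1.1] proved the estimate in (2) for each $\mathbf x$, for Kochergin flows with $\alpha$ in a dense $G_\delta$ set of Liouville numbers, and for $N$ in a set of full upper density. He proved a full prime number theorem for some weakly mixing, non-mixing flows (see also [Be]), and asked for a mixing example [K, Problem 1.4]. For horocycle flows there are results at products of two primes [FKR], and density at primes is known conditionally [KR]. To my knowledge, (PNT) was not known for any mixing flow. I also know of no result on all prime orbits of Kochergin or Arnol'd flows with Diophantine $\alpha$.

**Theorem A.** *Suppose that there are $\tau>0$ and integers $q_1<q_2<\cdots$ such that, for large $j$,*
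$$q_{j+1}\ge\exp(q_j^\tau),\qquad \|q_j\alpha\|\le q_{j+1}^{-0.99}.\tag{L}$$
*If $f$ has exponent $\beta\in(0,1)$, or if $f$ is smooth and the flow is weakly mixing, then (PNT) holds.*

**Theorem B.** *There is an absolute constant $\beta_0>0$ with the following property. Suppose that*
$$\|k\alpha\|\gg\frac1{k\log^2(2k)}\qquad(k\ge1),\tag{D}$$
*as is the case for almost every $\alpha$. If $f$ has exponent $\beta\in[0,\beta_0)$ and $\int f=1$, then (PNT) holds.*

**Corollary C.**

1. *Fix a roof of exponent $\beta\in(0,1)$. For a dense $G_\delta$ set of $\alpha$, (2) holds along a set of $N$ of full upper density. This recovers Kanigowski's theorem, uniformly in $\mathbf x$.*
2. *There is a real-analytic, volume-preserving, mixing diffeomorphism $T$ of a three-dimensional torus such that $\frac1N\sum_{p\le N}\psi(T^p\mathbf x)\log p\to\int\psi\,d\mu$ uniformly in $\mathbf x$, for every continuous $\psi$.*
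3. *In Theorem B, the prime orbit of $\pi(x,s)$ is dense whenever $x+n\alpha\ne0$ for all $n\ge0$.*

**Scope.** The constant $\beta_0$ is very small, and Diophantine $\alpha$ with larger $\beta$ remains open. We assume (1) for all $i$, whereas [K] uses only $i\le2$. The stronger assumption holds in the standard smooth models, where the Hamiltonian near the fixed point is homogeneous or is a Morse saddle.

**Methods.** Theorem A develops the periodic approximation method of [K] and [KLR], and uses the short interval theorem of [MRSTT]. For Theorem B we treat Birkhoff sums of $f$ like digital functions. The idea of removing blocks of digits until a Gowers norm remains comes from Mauduit–Rivat [MR], Spiegelhofer [Sp] and Drmota–Müllner–Spiegelhofer [DMS].

**Notation.** Write $e(x)=e^{2\pi ix}$, $\mathcal L=\log N$, and $\mathbb E$ for averages. Birkhoff sums are denoted by $S_nf$, $n\in\mathbb Z$. Throughout, $N$ is large. Implied constants may depend on $\alpha,f,\psi$, but never on the starting point.

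## 2. Test functions

The map $(x,s)\mapsto(x-\alpha,-s)$ conjugates the reversed flow to the flow of $(-\alpha,f)$. So we treat only the sign $+$. Constant $\psi$ are covered by the prime number theorem. We may replace the weight $\log p$ by the von Mangoldt function $\Lambda$.

Let $\pi_*\Psi$ denote the sum of $\Psi$ over the fibres of $\pi$. Since $\pi$ is a surjective local homeomorphism, a partition of unity gives $\pi_*C_c(\mathbb T^d\times\mathbb R)=C_c(X)$. Since $\inf f>0$, we have $\|\pi_*\Psi\|_\infty\ll\sup(1+s^2)|\Psi(x,s)|$. By approximation it therefore suffices to take $\psi=\pi_*\Psi$ with
$$\Psi(x,s)=e(\ell\cdot x)w(s),\qquad \ell\in\mathbb Z^d,\quad\hat w\in C_c^\infty(\mathbb R).$$
For $\mathbf x=\pi(x,s)$ we then have
$$a(t):=\psi(T_t\mathbf x)=\sum_n e(\ell\cdot x_n)\,w(t-t_n),\qquad x_n=x+n\alpha,\quad t_n=S_nf(x)-s.\tag{3}$$
Terms with $t_n=\pm\infty$ are omitted.

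The $t_n$ are uniformly separated and $w$ is a Schwartz function. We will use the following consequence repeatedly. For any interval $I$, the terms with $t_n\notin I$ contribute $O(1)$ in total to $\sum_{m\in I}|a(m)|$ and to $\int_I|a|$. Each other term contributes $O(1)$.

## 3. Proof of Theorem A

Write $n\sim N$ for $N<n\le2N$, and put
$$\Lambda_z(n)=\prod_{p<z}\frac{p}{p-1}1_{p\nmid n},\qquad z_N=\exp(\mathcal L^{1/10}),\qquad\Lambda^\sharp=\Lambda_{z_N}.$$

### 3.1. Arithmetic inputs

**(I1)** [MRSTT, Theorem 1.1(ii)]. Let $H=N^{0.34}$ and $A>0$. For $y\in[N,2N]$ outside a set of measure $O_A(N\mathcal L^{-A})$, every real polynomial $G$ of degree at most $200$ satisfies
$$\Big|\sum_{y<n\le y+H}(\Lambda-\Lambda^\sharp)(n)e(G(n))\Big|\le H\mathcal L^{-A}.$$

**(I2)** Vinogradov's estimate [IK, Theorem 13.6]. Put $S(\xi)=\sum_{n\sim N}\Lambda(n)e(n\xi)$. There is an absolute $C$ such that, if $1\le V\le N^{2/5}$ and $|S(\xi)|>CN\mathcal L^4V^{-1/2}$, then $\|r\xi\|\le V/N$ for some $1\le r\le V$.

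**(I3)** Burgess [Bu, Lemma 7]. If $\chi$ is primitive modulo $m$ and $i_1,\dots,i_4\in[1,H]$ are distinct, then
$$\mathbb E_{n\bmod m}\ \chi(n+i_1)\chi(n+i_2)\bar\chi(n+i_3)\bar\chi(n+i_4)\ll m^{-1/3}H^3.$$
By the Chinese remainder theorem, the bound holds for imprimitive characters with the conductor on the right.

**(I4)** The fundamental lemma [IK, Lemma 6.3]. A sieve of bounded dimension by primes below $z_N$ has upper and lower weights bounded by $1$ and supported on $[1,N^{0.002}]$, whose main terms have relative error $O(z_N^{-2})$.

**(I5)** Let $m\le N^{0.37}$, and let $I\subset(N,2N]$ be an interval of length $Y\asymp N^{0.99}$. For $\chi$ modulo $m$ put $\Theta(\chi)=\sum_{n\in I}\Lambda(n)\chi(n)$. If $\chi$ has conductor at most $\mathcal L^A$, then $\Theta(\chi)=1_{\chi=\chi_0}Y+O_A(Y\mathcal L^{-A})$ by [PPS]. Moreover,
$$\sum_{\chi\bmod m}|\Theta(\chi)|\ll Y\mathcal L^{16}.\tag{4}$$

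To see (4), use the explicit formula up to height $N$. A zero $\sigma+i\gamma$ contributes $O(N^\sigma/\max(T_0,|\gamma|))$, where $T_0=N/Y$. By [Mo, Theorem 12.1] and the trivial count, the $L$-functions modulo $m$ have altogether
$$\ll(mT)^{\min(1,\,5(1-\sigma)/2)}\mathcal L^{14}$$
zeros with real part at least $\sigma$ and height at most $T$. Since $(mT_0)^{5/2}\le N$, each dyadic range of $T\ge T_0$ and each strip of width $1/\mathcal L$ contributes $O(Y\mathcal L^{14})$. This gives (4).

### 3.2. Local structure of orbits

**Lemma 1.** *There is $\kappa>0$ with the following property. Let $j$ be large, $q=q_j$, $Q=q_{j+1}$, and let $I$ be an interval of length $H\le Q^{0.96}$. Then one of the following holds.*

*(a) $\sum_{n\in I}|a(n)|\ll q+HQ^{-\kappa}$.*

*(b) On $I$ we have $a(t)=b(G(t))+O(Q^{-\kappa})$. Here $G$ is a real polynomial of degree at most $200$, and $b(t)=\sum_{|h|\ll\omega}c_he(ht/\omega)$ for a real number $\omega\gg q$, with*
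$$b,b'\ll1,\qquad\sum_h|c_h|\ll q,\qquad\sum_{n\in I}|b(n)|\ll q(1+H/\omega).$$
*If $H\le Q^{1/3}$, we can take $G(t)=t$.*

*Proof.* Note that $q=Q^{o(1)}$. Put $\rho=Q^{-0.001}$. Call $n$ *clear* if $x_n,\dots,x_{n+q-1}$ are all at distance at least $\rho$ from the singularity. For smooth roofs every $n$ is clear.

If $n$ is not clear, then $t_{n+q}-t_n\gg\rho^{-\beta}$. So if no clear $n$ has $t_n\in I$, then $I$ contains $O(q(1+H\rho^\beta))$ of the $t_n$ (none, for smooth roofs). This gives (a).

Otherwise, reindex and translate time so that $0$ is clear and $t_0=0\in I$. Let $\epsilon\equiv q\alpha$ with $|\epsilon|\le Q^{-0.99}$, and put
$$U=Q^{0.97},\qquad g(u)=S_qf(x+u\epsilon),\qquad\omega=g(0).$$
For $|u|\le U$ the points involved stay at distance at least $\rho/2$ from the singularity. Hence $g^{(i)}(u)\ll_i q\rho^{-1}Q^{-0.989i}$.

Let $P$ be the polynomial with $P(0)=0$ such that $P(u+1)-P(u)$ is the Taylor polynomial of $g$ of degree $100$. For integers $|u|\le U$ and $0\le v<q$, the cocycle identity gives
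$$t_{uq+v}=P(u)+S_vf(x)+O(Q^{-0.017}),\qquad x_{uq+v}=x_v+O(Q^{-0.02}).$$
For complex $|u|\le U$ we have
$$P'(u)=\omega+O\big(Q^{-0.987}(1+|u|)\big)=\omega+O(Q^{-0.017}).\tag{5}$$
Since $\omega\gg q$ is large, Rouché's theorem shows that $P$ has a holomorphic inverse $u(t)$ on $|t|<U$, bounded by $U$. For $t\in I$,
$$t-t_{uq+v}=\omega(u(t)-u)-S_vf(x)+O\big(Q^{-0.017}(1+|u(t)-u|)\big).$$

Define the $\omega$-periodic function
$$b(t)=\sum_{u\in\mathbb Z}\sum_{0\le v<q}e(\ell\cdot x_v)\,w\big(t-u\omega-S_vf(x)\big).$$
Compare $a(t)$ with $b(\omega u(t))$ term by term for $|u-u(t)|\le Q^{0.001}$, and use the decay of $w$ for the remaining terms. This gives $a(t)=b(\omega u(t))+O(Q^{-0.01})$.

The points $u\omega+S_vf(x)$ are uniformly separated, with $q$ of them in each period. Also $|c_h|\le q\omega^{-1}|\hat w(h/\omega)|$. This gives the stated bounds for $b$.

By Cauchy's estimates, the degree $200$ Taylor polynomial $G$ of $\omega u(t)$ has error $O(Q^{-1})$ on $I$. If $H\le Q^{1/3}$, then (5) gives $\omega u(t)=t+O(Q^{-0.3})$. ∎

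**Lemma 2.** *Let $j$ be large, $1\le H\le q_{j+1}^{1/3}$ an integer, $|\nu|\le B$, and $\mathcal J$ an interval of integers. Put*
$$\Delta=H^{-3}\sum_{\substack{1\le i_1,\dots,i_4\le H\\ i_1+i_2=i_3+i_4}}\Big|\mathbb E_{n\in\mathcal J}\,\nu(n+i_1)\nu(n+i_2)\bar\nu(n+i_3)\bar\nu(n+i_4)\Big|.$$
*Then*
$$\mathbb E_{n\in\mathcal J}\,\nu(n)a(n)\ll q_j\Delta^{1/4}+B\big(q_j/H+q_{j+1}^{-\kappa}+H/|\mathcal J|\big).$$

*Proof.* Replace $n$ by $n+i$, average over $1\le i\le H$, and apply Lemma 1 for each $n$. Up to the stated errors, the average is $\ll q_j\,\mathbb E_n\|F_n\|_\infty$, where $F_n(\theta)=\mathbb E_i\,\nu(n+i)e(i\theta)$. Since $F_n$ has degree at most $H$, we have $\|F_n\|_\infty^4\ll H\int|F_n|^4$. Now apply Hölder's inequality and expand. ∎

Quadruples with a repeated entry contribute $O(B^4/H)$ to $\Delta$.

### 3.3. Replacing $\Lambda$ by $\Lambda^\sharp$

**Proposition 3.** $\sum_{n\sim N}(\Lambda-\Lambda^\sharp)(n)a(n)=o(N)$.

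*Proof.* Choose $j$ so that $q=q_j$ and $Q=q_{j+1}$ satisfy $q^{2.8}\le N<Q^{2.8}$. Let $A$ be large in terms of $\tau$ and $\kappa$.

Suppose first that $q\le\mathcal L^A$. Since $H=N^{0.34}\le Q^{0.96}$, Lemma 1 applies on each interval $(y,y+H]$. By (I1) with exponent $A+1$, the sum over this interval is $o(H)$ for $y$ outside a set of measure $o(N/\mathcal L)$. Averaging over $y$ proves the claim.

Now suppose that $q>\mathcal L^A$. Then $Q\ge\exp(\mathcal L^2)$ by (L), so Lemma 1 applies to all of $(N,2N]$ with $G(t)=t$. In case (a), or if $\omega>q\mathcal L^2$, we have $\sum_{n\sim N}|a(n)|\ll N\mathcal L^{-2}$, which suffices. We may therefore assume that
$$a(t)=b(t)+O(1/N),\qquad b(t)=\sum_{|h|\le N^{0.36}}c_he(ht/\omega),\qquad\sum|c_h|^2\ll1,$$
with $q\ll\omega\le N^{0.36}$.

*Case 1: $\|m/\omega\|>N^{-0.995}$ for all $1\le m\le N^{0.365}$.*

The lattice $\{(mN^{-0.36},\,N(m/\omega-l)):m,l\in\mathbb Z\}$ has covolume $N^{0.64}$ and no nonzero vector of sup norm at most $N^{0.005}$. For $V\le N^{2/5}$, its number of nonzero vectors of norm at most $V$ is therefore
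$$\ll VN^{-0.005}+V^2N^{-0.64}\ll VN^{-0.005}.$$
Apply (I2), and the divisor bound to $m=rh$. It follows that $O(VN^{-0.004})$ values $0<|h|\le N^{0.36}$ have $|S(h/\omega)|>CN\mathcal L^4V^{-1/2}$. Summing over dyadic $V$ gives
$$\sum_{0<|h|\le N^{0.36}}|S(h/\omega)|^2\ll\mathcal L^9(N^{1.996}+N^{1.96}).$$
By Cauchy–Schwarz, $\sum_{n\sim N}\Lambda(n)b(n)=c_0N+o(N)$.

By (I4), up to an $\ell^1$ error $o(N)$, we may replace $\Lambda^\sharp(n)$ by $\sum_{r\mid n,\ r\le N^{0.002}}\lambda_r$ with $|\lambda_r|\le\mathcal L$. For each $r$, the points $rh/\omega$ are $N^{-0.995}$-separated modulo $1$. Hence $\sum_{h\ne0}|c_h|/\|rh/\omega\|\ll N^{0.995}$, again by Cauchy–Schwarz. Summing geometric series gives $\sum_{n\sim N}\Lambda^\sharp(n)b(n)=c_0N+o(N)$.

*Case 2: $\|m/\omega\|\le N^{-0.995}$ for some $1\le m\le N^{0.365}$.*

Then $m\gg\omega\gg q$, and $b(t+m)-b(t)\ll\omega N^{-0.995}$. Divide $(N,2N]$ into intervals $I$ of length $Y\asymp N^{0.99}$. On $I$, the sequence $a$ is within $O(N^{-0.005})$ of the $m$-periodic extension of its values on the set $\mathcal J$ of the first $m$ integers of $I$. Therefore
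$$\sum_{n\in I}\Lambda(n)a(n)=\sum_{\chi\bmod m}a_\chi\Theta(\chi)+o(Y),\qquad a_\chi=\frac1{\varphi(m)}\sum_{n\in\mathcal J}a(n)\bar\chi(n)\ll1.$$

Put $H=\lceil\mathcal L^{80+4/\tau}\rceil$. If $\chi$ has conductor greater than $H^{12}$, then (I3) gives $\Delta\ll1/H$ for $\nu=\bar\chi$. Apply Lemma 2 at the preceding index $j-1$. Since $q_{j-1}\le\mathcal L^{1/\tau}$ and $q>\mathcal L^A$, it gives $a_\chi\ll\mathcal L^{-20}m/\varphi(m)\ll\mathcal L^{-19}$. By (4), these characters contribute $o(Y)$.

The first part of (I5) handles the at most $H^{24}$ other characters. So the sum equals $Ya_{\chi_0}+o(Y)$.

By (I4), the mean of $\Lambda^\sharp$ on $\{n\in I:n\equiv v\bmod m\}$ is
$$(1+o(1))\prod_{p\mid m,\ p<z_N}\frac p{p-1}1_{p\nmid v}.$$
Since $\sum_{p\mid m,\ p\ge z_N}1/p=o(1)$, we also get $\sum_{n\in I}\Lambda^\sharp(n)a(n)=Ya_{\chi_0}+o(Y)$. ∎

### 3.4. Reducing to a fixed modulus

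Fix a large $j_0$. For each $j\ge j_0$ with $z:=q_j^{100}<z_N$, put
$$z'=\min(q_{j+1}^{100},z_N),\qquad\nu=\Lambda_{z'}-\Lambda_z,\qquad H=\lfloor\min(q_{j+1},N)^{1/3}\rfloor.$$
We apply Lemma 2 with $\mathcal J=(N,2N]$. Here $B\ll\log H$ and $q_j\le H^{1/100}$.

Take distinct $i_1,\dots,i_4$, and let $\mathfrak D$ be the product of their six differences. Expand the correlation of $\nu$ into $16$ signed terms. By (I4), each term is
$$\mathfrak S\prod_{z\le p<z'}\big(1+O(p^{-2}+p^{-1}1_{p\mid\mathfrak D})\big)+O(1/z).$$
The factor $\mathfrak S\ll\log^4z$ comes from the primes below $z$ and is the same in all terms. The signs sum to zero, so the correlation is
$$\ll\log^4z\,\Big(z^{-1}+\sum_{r\mid\mathfrak D,\ r\ge z}r^{-0.99}\Big).$$

If $r\mid\mathfrak D$, some nonzero difference is a multiple of a divisor of $r$ of size at least $r^{1/6}$. This happens for a proportion $O(r^{-0.16})$ of the quadruples. Hence $\Delta\ll z^{-1/8}+B^4/H$, and Lemma 2 gives $\mathbb E_{n\sim N}\,\nu(n)a(n)\ll1/q_j$.

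Sum over $j$ and use Proposition 3. With $z_0=q_{j_0}^{100}$, we obtain
$$\limsup_{N\to\infty}\ \sup_{\mathbf x}\big|\mathbb E_{n\sim N}(\Lambda-\Lambda_{z_0})(n)a(n)\big|\ll1/q_{j_0}.\tag{6}$$

The function $\Lambda_{z_0}$ has mean $1$ and a fixed period $W$. Take any residue $v$ and any points $\mathbf x_N$. Let $\nu$ be a vague subsequential limit of
$$\frac WN\sum_{n\sim N,\ n\equiv v\bmod W}\delta_{T_n\mathbf x_N}.$$
It is finite and $T_W$-invariant. Along the same subsequence, the time averages over $[N,2N]$ converge to $\bar\nu=\frac1W\int_0^W(T_t)_*\nu\,dt$.

Every finite flow-invariant measure is a multiple of $\mu$. Indeed, it gives no mass to the separatrices, which have infinite length. So it lifts to $\sigma\times ds$ with $\sigma$ invariant under the translation, and $\sigma$ is a Haar measure. Thus $\bar\nu=c\mu$.

By weak mixing, $\mu$ is ergodic for $T_W$, hence extreme among $T_W$-invariant probability measures. So $\nu=c\mu=\bar\nu$. It follows that, uniformly in $\mathbf x$,
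$$\sum_{n\sim N}\Lambda_{z_0}(n)a(n)=\int_N^{2N}a(t)\,dt+o(N).$$
Let $j_0\to\infty$ in (6) and sum over dyadic intervals. This proves Theorem A. ∎

## 4. Proof of Theorem B

Put
$$\Omega_R=R^\beta\log^6R,\qquad\Omega=\Omega_N,\qquad Z=N^{1/10000}.$$
All powers of $\Omega$ below have absolute exponents. We take $\beta_0$ so small that each of them is below $Z^{1/10}$ for large $N$.

We use the following consequences of (D), for $M=O(N)$.

* Any $M$ consecutive points of a rotation orbit are $\gg1/(M\mathcal L^2)$-separated and $O(\mathcal L^2/M)$-dense.
* In particular, $O(1+M\rho\mathcal L^2)$ of them lie within $\rho$ of $0$.
* Consecutive denominators of $\alpha$ of size $O(N)$ have ratio $O(\mathcal L^2)$.

Fix a smooth even function $\zeta$, nonincreasing on $[0,\infty)$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. For large $R$ put
$$f_R(y)=f(y)-(f(y)-1)\zeta(R\|y\|),\qquad f_R(0)=1,\qquad c_R=\int f_R.$$
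The functions $f_R$ are smooth, uniformly positive and nondecreasing in $R$. They equal $f$ for $\|y\|\ge1/R$. They satisfy $f_R\ll\Omega_R$ and $0\le1-c_R\ll\Omega_R/R$. Moreover,
$$f_R=c_R+g_R(\cdot+\alpha)-g_R,\qquad g_R^{(i)}\ll R^i\Omega_R\quad(i=0,1,2).\tag{7}$$
Indeed, integration by parts gives $\hat f_R(k)\ll R^\beta(\log R)|k|^{-1}(1+|k|/R)^{-4}$, and (D) gives $\sum_{K<k\le2K}\|k\alpha\|^{-1}\ll K\log^3(2K)$. Solving the equation by Fourier series yields (7).

From now on $R=\Omega^3$ and $F(n)=S_n(f_N-f_R)(x)$.

**Proposition 4.** *Uniformly in $x$, in $\xi\in\mathbb R$, in intervals $I\subset[1,N]$, and in $\mathcal L^{-1/4}\ll|\lambda|\ll1$,*
$$\sum_{n\in I}\Lambda(n)e(\lambda F(n)+\xi n)\ll N\Omega^{-5}.$$

### 4.1. Proposition 4 implies Theorem B

Among the intervals $[t_n,t_{n+1}]$ that meet $[1,N]$, only $O(\mathcal L^2)$ have $\|x_n\|\le1/N$. On each of these, $\sum|a|$ and $\int|a|$ are $O(1)$. On each of the $O(\mathcal L^2)$ complementary intervals, $a$ agrees, up to an error $O(1)$ in $\ell^1$ and $L^1$, with a function (3) for the roof $f_N$.

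So it suffices to prove, for the roof $f_N$ and every interval $I\subset[1,N]$, that
$$\sum_{m\in I}\Lambda(m)a(m)=\int_Ia+o(|I|)+O(N\mathcal L^{-3}).\tag{8}$$
Reindex so that $t_0\le0<t_1$. By (7), $t_n=n+O(\Omega)$ for $|n|\le3N$. Hence $\int_Ia=1_{\ell=0}\hat w(0)|I|+O(\Omega)$.

Put $L=\mathcal L^{1/4}$. Write $w=w_1+w_2$ with $\hat w_1(\lambda)=\hat w(\lambda)\zeta(L\lambda)$, and correspondingly $a=a_1+a_2$. Then
$$|w_1(u)|+L|w_1'(u)|\ll L^{-1}(1+|u|/L)^{-10}.$$

*Low frequencies.* If $\ell\ne0$, partial summation gives $a_1\ll\int|w_1'|\ll1/L$.

If $\ell=0$, put $R'=\mathcal L^{10}$ and $\mathcal E=\bigcup_n[t_n+f_{R'}(x_n),t_{n+1}]$. Apply partial summation to the coboundary in (7), and then compare with an integral:
$$\begin{aligned}c_{R'}a_1(t)&=\sum_nf_{R'}(x_n)w_1(t-t_n)+O(\Omega_{R'}/L)\\&=\hat w(0)-(w_1*1_{\mathcal E})(t)+O(\Omega_{R'}/L).\end{aligned}$$
Here $\Omega_{R'}/L=o(1)$ and $c_{R'}=1+o(1)$. By (7),
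$$|\mathcal E\cap[-2N,2N]|\le\sum_{|n|\le3N}(f_N-f_{R'})(x_n)\ll N\mathcal L^{-9}.$$
So for every $\ell$, the prime number theorem shows that $\sum_{m\in I}\Lambda(m)a_1(m)$ equals the right side of (8).

*High frequencies.* Put
$$t_n'=t_n-F(n)=v_0+c_Rn+g_R(x_n),\qquad A(v)=\sum_ne(\ell x_n)w_2(v-t_n'),$$
where $v_0$ is a constant. Both $a_2$ and $A$ are bounded.

For an integer $m\in[1,N]$, compare $a_2(m)$ with $A(m-F(m))$. If $C$ is large, the terms with $|n-m|>C\Omega$ contribute $O(1/\Omega)$ to both. The other terms coincide unless $\|x_n\|\le1/R$ for some $|n-m|\le C\Omega$. This excludes $\ll\Omega(1+N\mathcal L^2/R)\ll N/\Omega$ values of $m$. Thus
$$\sum_{m\le N}|a_2(m)-A(m-F(m))|\ll N/\Omega.$$

Expand $e(\ell y-\lambda g_R(y))=\sum_k\gamma_k(\lambda)e(ky)$. By (7), $\gamma_k(\lambda)\ll\min(1,(R\Omega/k)^2)$ for bounded $\lambda$. Poisson summation in $n$ gives
$$A(v)=\frac1{c_R}\sum_{k,l\in\mathbb Z}\hat w_2(\lambda_{kl})\gamma_k(\lambda_{kl})\,e\big(kx+\lambda_{kl}(v-v_0)\big),\qquad\lambda_{kl}=\frac{k\alpha+l}{c_R}.$$
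Only frequencies with $1/(2L)\le|\lambda_{kl}|\ll1$ occur. The coefficients have absolute sum $O(R\Omega)=O(\Omega^4)$. Proposition 4 now gives $\sum_{m\in I}\Lambda(m)a_2(m)\ll N\mathcal L/\Omega$, which proves (8).

It remains to prove Proposition 4. Put
$$r=9994,\qquad D=2r+2,\qquad J=\lfloor Z\rfloor,\qquad R_0=R,\qquad R_j=Z^{j+5}\quad(1\le j\le r+1).$$
Then $R_{r+1}=N$. With $h_j=f_{R_{j+1}}-f_{R_j}$, we have $F(n)=\sum_{j=0}^rS_nh_j(x)$.

### 4.2. A Gowers norm estimate

A *cube* is a tuple $\mathbf n=(n_\omega)_{\omega\in\{0,1\}^D}$ with $n_\omega=n_0+\omega\cdot\mathbf k$, where $n_0\in\mathbb Z$ and $\mathbf k\in\mathbb Z^D$. Let $\mathcal C$ be complex conjugation. The Gowers norm of a finitely supported sequence is defined by
$$\|u\|_{U^D}^{2^D}=\sum_{\mathbf n}\prod_\omega\mathcal C^{|\omega|}u(n_\omega).$$
We use the Gowers–Cauchy–Schwarz inequality
$$\Big|\sum_{\mathbf n}\prod_\omega\mathcal C^{|\omega|}u_\omega(n_\omega)\Big|\le\prod_\omega\|u_\omega\|_{U^D}$$
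and its analogue for box norms [GT, Appendix B].

Let $\mathcal P_I$ be the set of cubes with all vertices in $I$. Put $\mathcal P_M=\mathcal P_{[0,M)}$, so that $|\mathcal P_M|\asymp M^{D+1}$. Define
$$E_y(n)=e(\lambda S_nh_0(y)),\qquad\Gamma(M)=\sup_{y,\ |I|\le M}\frac{\|1_IE_y\|_{U^D}^{2^D}}{|\mathcal P_M|}\le1,$$
where $I$ runs over intervals of integers.

**Lemma 5.** *If $\beta_0$ is small enough, then $\Gamma(DJ)\le\Omega^{-20\cdot2^D}$.*

*Proof.* We show that, for integers $M\ge Z^{1/2}$ and $M\Omega^{14}\le M_1\le DJ$,
$$\Gamma(M_1)\le\vartheta\,\Gamma(M),\qquad\vartheta=\begin{cases}N^{-c\beta}&(\beta>0),\\1-\mathcal L^{-2/3}&(\beta=0),\end{cases}\tag{9}$$
with an absolute $c>0$.

This suffices. If $\beta>0$, then $\Omega\le N^{2\beta}$, so (9) can be iterated at least $c'/\beta$ times with an absolute $c'>0$. The resulting bound $N^{-cc'}$ does not depend on $\beta$, so it proves the lemma for small $\beta$. If $\beta=0$, we can iterate $\gg\mathcal L/\log\mathcal L$ times and obtain the bound $\exp(-\mathcal L^{1/4})$.

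Note that $h_0=f-1$ for $1/R_1\le\|y\|\le1/(2R)$, and that $h_0^{(i)}(y)\ll_i\mathcal L\|y\|^{-\beta-i}$ everywhere.

*Step 1: averaging over small cubes.* Fix $y$ and $|I|\le M_1$. Put
$$\Pi(\mathbf n)=\prod_\omega\mathcal C^{|\omega|}E_y(n_\omega),\qquad\mathcal K\big((y_\omega)\big)=\mathbb E_{\mathbf m\in\mathcal P_M}\prod_\omega\mathcal C^{|\omega|}E_{y_\omega}(m_\omega).$$
In the sum defining the norm, replace $\mathbf n$ by $\mathbf n+\mathbf m$ and average over $\mathbf m\in\mathcal P_M$. Use the identity $E_y(n+m)=E_y(n)E_{y+n\alpha}(m)$.

For each $\mathbf n$, the average is at most $\Gamma(M)$ in modulus by Gowers–Cauchy–Schwarz, even when the cutoffs $1_I$ are active. Only $O(MM_1^D)$ relevant cubes have a vertex within $M$ of an endpoint of $I$. Hence
$$\|1_IE_y\|_{U^D}^{2^D}=\sum_{\mathbf n\in\mathcal P_I}\Pi(\mathbf n)\,\mathcal K(y+\mathbf n\alpha)+O\big(\Gamma(M)MM_1^D\big).\tag{10}$$

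We have $|\mathcal K|\le\Gamma(M)$. Also
$$1_{[0,M)}\partial_yE_y=2\pi i\lambda\sum_{0\le m<M}h_0'(y+m\alpha)\,1_{(m,M)}E_y.$$
So Gowers–Cauchy–Schwarz gives a derivative bound that is again proportional to $\Gamma(M)$:
$$\partial\mathcal K/\partial y_\omega\ll\Gamma(M)\,S_M|h_0'|(y_\omega).\tag{11}$$

Put $\rho=1/(M\Omega^2)$. All but $O(M_1/\Omega)$ of the $n\in I$ satisfy $\|y+(n+m)\alpha\|\ge2\rho$ for $0\le m<M$. For such $n$, and $y'$ within $\rho$ of $y+n\alpha$, spacing gives
$$S_M|h_0'|(y')\ll\mathcal L\rho^{-\beta}(\rho^{-1}+M\mathcal L^3)\ll M\Omega^3.\tag{12}$$

*Step 2: shifts that almost fix $\mathcal K$.* Choose a denominator $q\in[M\Omega^5,M\Omega^6]$ of $\alpha$. Put
$$K=\lfloor Z^{\beta/(10D)}\rfloor,\quad\delta=\frac1{qK^3}\quad(\beta>0);\qquad K=2,\quad\delta=\frac{\epsilon^2}q\quad(\beta=0),$$
where $\epsilon>0$ is a small constant. In both cases $K\le\Omega$.

Define independent random integers $b_1,\dots,b_D$. Let $b_D$ be uniform on $\{0,q,\dots,(K-1)q\}$. For $i<D$, take $u_i$ uniform in $[0,\delta]$, and let $b_i\ge0$ be least with $\|b_i\alpha-u_i\|\le1/(q\Omega^6)$. Then $b_i\le q\Omega^7$.

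Take two independent copies $b_i^0,b_i^1$, and form the cube $b_\omega=\sum_ib_i^{\omega_i}$. It satisfies $b_\omega\ll M\Omega^{13}$ and $\|b_\omega\alpha\|\ll1/(M\Omega^4)$.

Shift $\mathbf n$ by this cube in (10). By (11) and (12), the value of $\mathcal K$ changes by $O(\Gamma(M)/\Omega)$, except for $O(M_1^{D+1}/\Omega)$ cubes. Average over the shift and apply Gowers–Cauchy–Schwarz for box norms:
$$\|1_IE_y\|_{U^D}^{2^D}\le\Gamma(M)\Big(\sum_{\mathbf n\in\mathcal P_I}\mathcal B(y+n_0\alpha)+O(M_1^{D+1}/\Omega)\Big).\tag{13}$$
Here $\mathcal B(y')\in[0,1]$ is defined by $\mathcal B(y')^{2^D}=\mathbb E\prod_\omega\mathcal C^{|\omega|}E_{y'}(b_\omega)$.

By the cocycle identity,
$$\mathcal B(y')^{2^D}=\mathbb E\,e\Big(\pm\lambda\sum_{\omega\in\{0,1\}^{D-1}}(-1)^{|\omega|}\Phi\big(v_1^{\omega_1}+\dots+v_{D-1}^{\omega_{D-1}}\big)\Big).\tag{14}$$
In this formula $v_i\equiv b_i\alpha$ is within $1/(q\Omega^6)$ of $u_i$, and
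$$\Phi(v)=\sum_{\min(b_D^0,b_D^1)\le m<\max(b_D^0,b_D^1)}h_0(y'+m\alpha+v).$$
Only $|v|\le D\delta$ occurs. Terms whose argument is more than $1/(2R)$ from $0$ contribute $O(Kq\mathcal LR^{D+1})=O(q^2)$ to each derivative of $\Phi$ of order at most $D$.

*Step 3: the case $\beta>0$.* For all but $O(M_1/K)$ of the $n\in I$, the point $y'=y+n\alpha$ satisfies $\|y'+m\alpha\|\ge2D\delta$ for $0\le m<Kq$. Fix such a point. As in (12), $\Phi'\ll q\Omega^4$. So we may replace $v_i$ by $u_i$ in (14) at a cost $O(\Omega^{-2})$.

Outside an event of probability $O(1/K)$, we have $b_D^0\ne b_D^1$ and $|u_i^1-u_i^0|\ge\delta/K$ for $2\le i<D$. Then $\Phi$ has at least $q$ terms, so one argument lies within $2/q$ of $0$. Since $D$ is even, $f^{(D)}$ is positive on both sides of $0$. Hence $\Phi^{(D)}\gg q^{D+\beta}$.

Therefore the phase in (14), as a function of $u_1^1$, has second derivative of modulus $\gg|\lambda|(\delta/K)^{D-2}q^{D+\beta}$. By the second derivative test, its average over $u_1^1\in[0,\delta]$ is
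$$\ll\big(|\lambda|q^\beta K^{-4D}\big)^{-1/2}\ll1/K,$$
because $q^\beta\ge K^{5D}$. Thus $\mathcal B(y')\ll K^{-1/2^D}$, and (13) gives (9).

*Step 4: the case $\beta=0$.* Call $y'$ *good* if $y'+m\alpha\in[2\epsilon/q,3\epsilon/q]$ for some $0\le m<q$. Suppose that $y'$ is good and $b_D^0\ne b_D^1$.

That one term contributes $\asymp(q/\epsilon)^{D-1}$ to $|\Phi^{(D-1)}|$. The others contribute $O(q^{D-1})$, since the arguments are $1/(2q)$-separated. So $|\Phi^{(D-1)}|\asymp(q/\epsilon)^{D-1}$ for small $\epsilon$.

With probability $\gg1$, we have $b_D^0\ne b_D^1$ and $|v_i^1-v_i^0|\ge\delta/2$ for all $i<D$. The phase in (14) then has modulus $\asymp|\lambda|\epsilon^{D-1}$, which is below $1/2$. Hence $\mathcal B(y')\le1-c_1\lambda^2$ for good $y'$, with a constant $c_1>0$.

The good set consists of $q$ disjoint intervals of total length $\epsilon$. Suppose that $|I|\ge M_1/2$. Apply the Denjoy–Koksma inequality with a denominator in $[q\Omega,q\Omega^2]$. It shows that $y+n\alpha$ is good for $\gg M_1$ values of $n$ in the middle third of $I$. Each such $n$ is the vertex $n_0$ of $\gg M_1^D$ cubes in $\mathcal P_I$. Since $\lambda^2\gg\mathcal L^{-1/2}$, (13) gives (9).

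If $|I|<M_1/2$, use $|\mathcal P_I|\le|\mathcal P_{M_1}|/2$ in (13) instead. ∎

### 4.3. Almost periods

For $j\ge1$ put $H_j=\lceil R_j/Z\rceil$. In $F(n)$, replace $S_nh_j(x)$ by $\mathbb E_{0\le i<H_j}S_{n+i}h_j(x)$. Since $h_j$ is supported within $1/R_j$ of $0$, this changes $F(n)$ for only $O(N\mathcal L^2/Z)$ values $n\le N$.

Put $H_0=1$, and for $0\le j\le r$ define
$$\tilde g_j=\mathbb E_{0\le i<H_j}(g_{R_{j+1}}-g_{R_j})(\cdot+i\alpha),\qquad G_j(n)=e\big(\lambda\tilde g_j(x+n\alpha)\big).$$
By (7), it suffices to prove Proposition 4 with the exponential replaced by
$$U(n)=e(\xi n)\prod_{j=0}^rG_j(n),$$
for arbitrary $\xi$.

For $j\ge1$, let $q_j\le R_j<q_j'$ be consecutive denominators of $\alpha$. Put $q_0=q_0'=1$ and $\theta_j=(q_j\alpha,q_j'\alpha)\in\mathbb T^2$.

**Lemma 6.** *We have $G_j(n+s)=G_j(n)+O(1/Z)$ for all $n$ if $j=0$ and $\|s\alpha\|\le Z^{-8}$, or if $j\ge1$ and $\|s\theta_j\|\le Z^{-3}$.*

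*Proof.* By (7), $\tilde g_j'\ll R_{j+1}\Omega$. This settles $j=0$. By telescoping, also $\tilde g_j(\cdot+\alpha)-\tilde g_j\ll\Omega/H_j$.

For $j\ge1$ drop the index. Let $\eta=q\alpha-p$ and $\eta'=q'\alpha-p'$ be the errors of the two convergents. Then $|\eta|,|\eta'|\le1/q'$ and $q'\eta-q\eta'=\pm1$.

Write $s\eta=l+\epsilon$ and $s\eta'=l'+\epsilon'$, with integers $l,l'$ and $|\epsilon|,|\epsilon'|\le Z^{-3}$. Then $\pm s=s_1+s_2$, where $s_1=q'l-ql'$ and $s_2=q'\epsilon-q\epsilon'$ are integers. We have
$$|s_2|\le2q'Z^{-3},\qquad\|s_1\alpha\|\le|l\eta'-l'\eta|=|\epsilon'\eta-\epsilon\eta'|\le2Z^{-3}/q'.$$
So translation by $s\alpha$ changes $\tilde g_j$ by $\ll\Omega|s_2|/H_j+R_{j+1}\Omega\|s_1\alpha\|\ll1/Z$. ∎

The next lemma supplies shifts that almost fix one factor while moving the argument of $G_0$ by a prescribed amount.

**Lemma 7.** *Let $K\ge1$ and $k'\in\mathbb Z$, with $k'=0$ or $K\ge N^{1/4}$. For all but $O(K/Z)$ integers $1\le k\le K$, the following holds. For every $0\le i<J$, each system below has an integer solution $|\sigma|\le N^{1/3}$.*

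*(a) For each $1\le j\le r$: $\ \|(k\sigma-i)\alpha\|\le Z^{-8}$ and $\|(k\sigma-i)\theta_j\|\le Z^{-8}$.*

*(b) For each $0\le j\le r$, if $k'\ne0$: $\ \|(k\sigma-i)\alpha\|\le Z^{-8}$ and $\|k'\sigma\theta_j\|\le Z^{-8}$.*

*Proof.* Each system has the form $\|\sigma\theta-v\|\le Z^{-8}$ in $\mathbb T^3$. Put $H=\lceil Z^{17}\rceil$. We claim that a solution exists if every integer vector $\mathbf l\in[-H,H]^3$ satisfies
$$\|\mathbf l\cdot v\|\le1/4\quad\text{or}\quad\|\mathbf l\cdot\theta\|\ge N^{-1/4}.\tag{15}$$

The kernel $W(y)=\prod_{i=1}^3\cos^{2H}(\pi y_i)$ has nonnegative Fourier coefficients. They are supported in $[-H,H]^3$, sum to $1$, and the constant coefficient is the largest. Let $\sigma$ be the difference of two independent uniform integers in $[1,N^{1/3}]$. Then $\mathbb E\,e(\sigma\,\mathbf l\cdot\theta)\ge0$ always, and it is at most $N^{-1/6}$ in the second case of (15). Hence
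$$\mathbb E\,W(\sigma\theta-v)\ge(2H+1)^{-3}-N^{-1/6}>e^{-Z}.$$
Since $W(y)\le e^{-Z}$ when $\|y\|>Z^{-8}$, the claim follows.

We now count the $k$ for which (15) can fail.

In (a), put $\nu=l_1+l_2q_j+l_3q_j'$. Then $\mathbf l\cdot v=i\nu\alpha$ and $\mathbf l\cdot\theta=k\nu\alpha$. Only $\nu$ with $\|\nu\alpha\|>1/(4Z)$ matter. For these we have
$$\|n\nu\alpha\|\ge2N^{-1/4}\qquad(1\le n\le H^4).$$
If $q_j'\le N^{1/10}$, this follows from (D), since $0<|n\nu|\le N^{1/5}$. Otherwise $\nu\alpha\equiv l_1\alpha+O(HN^{-1/10})$. This forces $l_1\ne0$, and (D) gives $\|n\nu\alpha\|\ge H^{-6}-O(H^5N^{-1/10})$, which suffices.

So the integers $k$ with $\|k\nu\alpha\|<N^{-1/4}$ are $H^4$-separated. They include $0$, so at most $K/H^4$ of them lie in $[1,K]$.

In (b), we have $\mathbf l\cdot v=il_1\alpha$, so only $l_1\ne0$ matters. Then $\mathbf l\cdot\theta$ equals $kl_1\alpha$ plus a quantity independent of $k$. By (D), the offending $k$ are again $H^4$-separated. Their number is at most $1+K/H^4\ll K/H^4$.

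Summing over $j$ and the $O(H^3)$ vectors $\mathbf l$ proves the lemma. ∎

### 4.4. Proof of Proposition 4

Let $k$ be non-exceptional in Lemma 7. We claim that, for every interval $\mathcal M$,
$$\sum_{m\in\mathcal M}U(km)\overline{U(k'm)}\ll|\mathcal M|\,\Omega^{-20}+N^{1/3}.\tag{16}$$

Apart from a linear phase and $G_0(km)$, the summand has at most $2r+1<D$ nonconstant factors. They are $G_j(km)$ for $j\ge1$ and, if $k'\ne0$, $\overline{G_j(k'm)}$ for $j\ge0$.

Number these factors. For the $l$-th factor and $0\le i<J$, let $\sigma_l(i)$ solve the corresponding system of Lemma 7. Repeat one family as needed to obtain $\sigma_1,\dots,\sigma_D$.

For $j\ge1$ we have $\|i\theta_j\|\le Z/R_1=Z^{-5}$. So by Lemma 6, the shift $m\mapsto m+\sigma_l(i)$ fixes the $l$-th factor up to $O(1/Z)$. Up to the same error, it acts on $G_0(km)$ as the translation of its argument by $i$.

Replace $m$ by $m+\sum_l\sigma_l(i_l)$, at a cost $O(N^{1/3})$, and average over $\mathbf i\in[0,J)^D$. For each $m$, the average equals
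$$\mathbb E_{\mathbf i}\ G_0(km+i_1+\dots+i_D)\prod_{l=1}^DB_l(\mathbf i)+O(1/Z),\tag{17}$$
where $|B_l|\le1$ and $B_l$ does not depend on $i_l$. The linear phase is a product of one-variable functions and has been absorbed into the $B_l$.

Embed the variables in $\mathbb Z/10DJ\mathbb Z$, and absorb the cutoffs $1_{[0,J)}(i_l)$ as well. Then $D$ applications of Cauchy–Schwarz remove the $B_l$. They bound the $2^D$-th power of the average in (17) by
$$\ll J^{-D-1}\|1_{[0,DJ)}G_0(km+\cdot)\|_{U^D}^{2^D}.$$
Up to a linear phase, $G_0(km+\cdot)$ equals $E_{x+km\alpha}$. So this quantity is $O(\Gamma(DJ))$, and Lemma 5 proves (16).

Now apply Vaughan's identity [IK, §13.4] to $\sum_{n\in I}\Lambda(n)U(n)$, with both parameters equal to $N^{1/3}$.

The type I sums with $k\le N^{1/3}$ contribute
$$\ll\mathcal L\sum_{k\le N^{1/3}}\ \max_{\mathcal M\subset[1,N/k]}\Big|\sum_{m\in\mathcal M}U(km)\Big|\ll N\mathcal L^2\Omega^{-20}.$$
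Here we used (16) with $k'=0$ on dyadic ranges of $k$, and the trivial bound for exceptional $k$.

Apart from $O(N^{1/3})$, the remainder consists of $O(\mathcal L^2)$ sums
$$\sum_{k\le K,\ m\le M,\ km\in I}\alpha_k\beta_mU(km),$$
with $K\le M\ll N^{2/3}$, $KM\ll N$, $\sum|\alpha_k|^2\ll K\mathcal L^3$ and $\sum|\beta_m|^2\ll M\mathcal L^3$. Those with $K<N^{1/4}$ are trivially negligible.

For the others, apply Cauchy–Schwarz in $m$ and use $2|\alpha_k\alpha_{k'}|\le|\alpha_k|^2+|\alpha_{k'}|^2$. By (16) and Lemma 7, the square of the sum is
$$\ll N\mathcal L^6\max_{k'\le K}\sum_{k\le K}\ \max_{\mathcal M\subset[1,M]}\Big|\sum_{m\in\mathcal M}U(km)\overline{U(k'm)}\Big|\ll N^2\mathcal L^6\Omega^{-20}.$$
The total is $O(N\mathcal L^5\Omega^{-10})$. This proves Proposition 4, and with it Theorem B. ∎

## 5. Proof of Corollary C

**1.** Choose a sequence $\Psi_i$ that is dense in $C_c(\mathbb T\times\mathbb R)$ for the weighted norm of Section 2. Let $\mathcal D_{N,i}(\alpha)$ be the left side of (2) for $\pi_*\Psi_i$, divided by $N$ and maximised over the sign.

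The supremum may be restricted to points $\pi(x,s)$ with $|s|\le N+O_i(1)$. So $\mathcal D_{N,i}$ is continuous in $\alpha$. For each $m$, consider the set of $\alpha$ for which some $M\ge m$ satisfies
$$\mathcal D_{N,i}(\alpha)<1/m\qquad\text{for all }i\le m\text{ and all integers }M\le N\le M^2.$$
This set is open. By Theorem A it contains every $\alpha$ satisfying (L), so it is dense. Intersect these sets over $m$.

**2.** Let $\alpha\in\mathbb T^2$ have coordinates whose denominators interlace as $r_1<r_2<\cdots$, with $r_{j+1}\ge e^{3r_j}$ for large $j$. Fayad [Fa] constructed a positive real-analytic roof over such a translation for which the special flow is mixing.

Put $q_j=r_{j-1}r_j$. For large $j$,
$$q_{j+1}\ge\exp(q_j^{1/2}),\qquad\|q_j\alpha\|\le r_j/r_{j+1}\le q_{j+1}^{-0.99}.$$
So Theorem A applies. The flow is uniquely ergodic on the compact manifold $X\cong\mathbb T^3$, so its time averages converge uniformly. Take $T=T_1$.

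**3.** There are infinitely many $M$ with $\|x_M\|<\min_{0\le n<M}\|x_n\|$. For large such $M$, (D) shows that this minimum is at least $M^{-2}$. By (7),
$$S_Mf(x)=S_Mf_{M^2}(x)=M+o(M).$$
So for each test function (3),
$$\int_0^{t_M}a=\hat w(0)\sum_{0\le n<M}e(\ell x_n)+O(1)=t_M\int\psi\,d\mu+o(t_M).$$
By Theorem B, the prime orbit equidistributes along $N=\lfloor t_M\rfloor$. In particular it is dense. ∎
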